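\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathfrak M}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title{Constant Topological Type without Topological Triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a holomorphic family of function germs with one-dimensional critical loci whose members are all topologically right equivalent, but which is not topologically trivial. This disproves the conjecture of Fern\'andez de Bobadilla that such a family is equisingular at the critical set. It also shows that adjacency is not a partial order on topological types.
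\end{abstract}

\section{Introduction and Earlier Results}

Let $f_t:(\C^{n+1},\mathbf 0)\to(\C,0)$ be a holomorphic family of germs, with $t$ in the closed unit disk $\D$, and let $\Sigma f_t$ be the critical locus of $f_t$. Two germs are {\it topologically right equivalent} if they differ by a homeomorphism of $(\C^{n+1},\mathbf 0)$. The family has {\it constant topological type} if each $f_t$ is topologically right equivalent to $f_0$. It is {\it topologically trivial} if, for small $t$, the homeomorphisms can be chosen on a common neighborhood of $\mathbf 0$ and continuously in $t$.

For isolated singularities the two notions agree, by the work of L\^e and Ramanujam \cite{LR}, Timourian \cite{Ti} and King \cite{Ki}. The case $n=2$ was settled recently in \cite{O2}.

\begin{thm}
If every $f_t$ has an isolated critical point and the Milnor number is constant, then the family is topologically trivial. In particular, constant topological type implies topological triviality.
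\end{thm}

Suppose now that $\dim_{\mathbf 0}\Sigma f_t=1$. In \cite{B}, Fern\'andez de Bobadilla calls the family {\it equisingular at the critical set} if there is an ambient topological trivialization of the family of curves $\Sigma f_t$ which respects the transversal Milnor numbers away from the origin. He proves the following, which we quote only in high dimensions.

\begin{thm}
A family which is equisingular at the critical set is topologically trivial. A family with constant generic L\^e numbers is equisingular at the critical set.
\end{thm}

Conjecture A of \cite{B} proposes that this condition, like the constancy of the Milnor number, can be read from the individual members of the family.

\begin{conj}\label{conj}
A family of germs with one-dimensional critical loci is equisingular at the critical set if and only if any two of its members are topologically equivalent.
\end{conj}

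We show that this fails even for right equivalence, and hence also for equivalence of the embedded zero sets.

\bigskip
\noindent{\bf Main Theorem.} {\it For some $n$, there is a polynomial family $f_t:(\C^{n+1},\mathbf 0)\to(\C,0)$, $t\in\D$, such that:

\smallskip
\noindent a) $\dim_{\mathbf 0}\Sigma f_t=1$ for all $t$;

\smallskip
\noindent b) every $f_t$ is topologically right equivalent to $f_0$;

\smallskip
\noindent c) some branch of $\Sigma f_0$ is not a limit of critical points of the $f_t$ with $t\neq0$.

\smallskip
\noindent Consequently, near $t=0$, the family is not equisingular at the critical set, and neither the functions $f_t$ nor the embedded hypersurfaces $V(f_t)$ form a topologically trivial family.}

\begin{rem}
It is remarked in \cite{B} that Conjecture A can be reduced to Conjecture B of that paper, which concerns the smoothness of an irreducible critical locus. We make no claim about Conjecture B. In our family, some branches of $\Sigma f_0$ disappear while others split, and the total number stays the same. This cannot happen when there is only one branch.
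\end{rem}

The disappearance of a branch adds vanishing cycles, as in the series of Iomdin \cite{Io}, and further deformations can remove vanishing cycles. The work lies in making these changes cancel in the integral Seifert form.

In Section 2, we find a class of non-isolated singularities which are determined by their Seifert forms and transversal types. Section 3 contains the arithmetic. In Section 4, we show how to carry out finitely many deformations inside one germ, so that their effects add. The Main Theorem is proved in Section 5, and we end with some questions.

The use of Seifert forms to find unexpected equivalences between {\it pairs} of isolated singularities goes back to Du Bois and Michel \cite{DM}. The closest predecessor of Section 3 is the recent counterexample to Zariski's multiplicity conjecture in \cite{O1}. From it we take the chains with a prescribed weight, the use of pure powers to kill Fourier coefficients of the spectrum and to make forms indefinite, and the appeal to strong approximation.

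\section{Standard Branches}

Let $X=(X_0,\dots,X_n)$ be the coordinates. We measure distance with a function $\rho=\sum|X_j|^{2e_j}$, for positive integers $e_j$, and let $\Sp_r:=\{\rho=r^2\}$.

A smooth complex function $\phi$ on a manifold is {\it fibered} at a point if either $\phi=0$ and $\phi$ is a submersion there, or $\phi\neq0$ and $\arg\phi$ is a submersion there. Its {\it page} is $\phi^{-1}(\R_{>0})$. We need a lemma of Milnor \cite{Mi}, with parameters.

\begin{lem}\label{milnor}
Let $f_t(X)$ be a polynomial in $(X,t)$, with $t$ in a closed polydisk and $f_t(\mathbf 0)=0$. Let $A$ be a semialgebraic set on which $|f_t|+\sum|X_j\,\partial f_t/\partial X_j|$ is positive and bounds $|\partial f_t/\partial t|$ up to a constant factor. Then, at points of $A$ with $X$ small,
$$df_t=\lambda\,\partial\rho\quad\text{implies}\quad\re(\lambda\overline{f_t})>0 .$$
In particular, the restriction of $f_t$ to $\Sp_r$ is fibered at these points.
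\end{lem}

\begin{proof}
Otherwise, the implication fails along an analytic arc $(X(s),t(s))$ with $X(0)=\mathbf 0$. Put $m=|f_t|+|\lambda|\rho$. By hypothesis, $m>0$ and $\partial f_t/\partial t=O(m)$ along the arc. There are $a,b>0$ with $s\,\partial\rho(X')=(a+o(1))\rho$ and $s\frac{d}{ds}f_t=(b+o(1))f_t$. The chain rule gives $bf_t=a\lambda\rho+o(m)$, and so $\re(\lambda\overline{f_t})>0$, a contradiction.

At a point where the restriction is not fibered, one has $df_t=\lambda\,\partial\rho$ with $\re(\lambda\overline{f_t})=0$.
\end{proof}

Throughout the paper, $k(z):=z_1^2+z_2^3$.

\begin{defn}
Let $G(v)$ be a weighted homogeneous polynomial in $n-2$ variables, with an isolated critical point. A branch $C$ of $\Sigma f$ is {\it standard of type $G$} if a neighborhood of $C-\{\mathbf 0\}$ has holomorphic coordinates $(\tau,z,v)$ such that:

\smallskip
\noindent i) $C$ is given by $z=v=0$, and $\tau$ restricts to a uniformizing parameter of $C$;

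\noindent ii) $f=\tau\,k(z)+G(v)$;

\noindent iii) the Jacobian determinant of $X$ with respect to $(\tau,z,v)$ has even winding number along a circle $|\tau|=\text{const}$ in $C$.
\end{defn}

The {\it model tube} is $S^1\times B^{2n}$, with the function $\tau k(z)+G(v)$, where $B^{2n}$ is a weighted ball. This function is fibered on the boundary. Its page $M_G$ there is a bundle over $S^1$, whose fiber is the Milnor fiber of $k+G$. The monodromy $\nu$ of this bundle on reduced homology is the inverse monodromy of $k$, tensored with the identity. Hence $\nu^2-\nu+1=0$, and $\nu-1$ is invertible over $\Z$. Therefore,
\begin{equation}\label{circle}
M_G\to S^1\ \text{ is an integral homology equivalence.}
\end{equation}

We write $L(f)$ for the $n$-th homology group of the page of $f$ on a small $\Sp_r$, with its Seifert linking form.

\begin{prop}\label{classify}
Let $n\geqslant4$. Let $f$ and $f'$ be polynomials whose critical loci at $\mathbf 0$ have dimension at most one, with all branches standard. Then $L(f)$ is unimodular. If there is a type-preserving bijection between the branches, and $L(f)\cong L(f')$, then $f$ and $f'$ are topologically right equivalent.
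\end{prop}

\begin{proof}
{\it Step 1: reduction to the sphere.} Near each point of $V(f)-\{\mathbf 0\}$, there is a smooth vector field $\xi$ with $\xi f=f$ and $\xi\rho=\rho$. At smooth points, this holds because $(f,\rho)$ is a submersion. On a branch, one combines the transversal Euler field with a field along which $f$ is constant. Off $V(f)$, Lemma \ref{milnor} gives local fields with $\xi f\in\R_{>0}f$ and $\xi\rho=\rho$.

Patching and rescaling, we obtain a field on a punctured ball with $\xi f=f$ and $\xi\rho>0$, and with $\xi\rho=\rho$ on $V(f)$. Its backward flow exists for all time and tends to $\mathbf 0$. It identifies the ball with the cone on $\Sp_r$, and $f$ with $(s,p)\mapsto sf(p)$. Thus it suffices to find a homeomorphism $\varphi$ of spheres with $f'\circ\varphi=\lambda f$, for some continuous $\lambda>0$. For the rest of the proof, we regard functions only up to such positive factors.

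\smallskip
{\it Step 2: enclosing the branches in balls.} Let $K=V(f)\cap\Sp_r$. Each singular circle of $K$ has a neighborhood $\T$ in $\Sp_r$ which is a copy of a model tube. The link $K$ is simply connected \cite{Mi}, and $K\cap\partial\T\to K\cap\T$ is an isomorphism on $\pi_1$. So the manifold $K^\circ$, obtained by removing the open tubes from $K$, is simply connected.

For each type $G$, fix a circle $c=S^1\times\{(0,v_0)\}$ in the boundary of the model tube, with $G(v_0)=0$. The copies of these circles bound disjoint embedded disks in $K^\circ$. A neighborhood of such a disk in $\Sp_r$ is a $2$-handle $D^2\times D^{2n-3}\times D^2$, on which $f$ is the last projection. Let $\mathcal N$ be the union of $\T$ and its handle, with corners rounded. It is a smooth ball.

There are two possible framings of $c$ in $K\cap\partial\T$. The one given by the disk is determined by the spin structure which $\T$ inherits from the sphere. Condition iii) fixes this spin structure. Hence the oriented pair $(\mathcal N,f)$ depends only on $G$.

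On $\partial\mathcal N$, the function $f$ is fibered, and its page is $M_G$ with a $2$-handle attached along $c$. This page and its boundary are simply connected, and the page is acyclic by \eqref{circle}. By the h-cobordism theorem, it is a $(2n-1)$-disk. The monodromy of an open book with this page is classified by the total space, as an oriented homotopy sphere \cite{Ce}. Since $\partial\mathcal N$ is the standard sphere, the open book on it is the trivial one.

\smallskip
{\it Step 3: comparison.} Replace each $\mathcal N$ by a standard ball in $\R^{2n-1}\times\C$, with the projection to $\C$ as its function. We obtain a smooth open book on a homotopy sphere. By altering the smooth structure near a point off the binding, and the monodromy in a disk accordingly, we may assume that this sphere is standard.

The parts of the page that we removed and inserted are contractible, and are attached along disks. So the homotopy type of the page and the Seifert form are unchanged. The page is $(n-2)$-connected by \cite{KM}. By \cite{Si}, its $(n-1)$-st homology is a quotient of the sum, over the branches, of the groups $\operatorname{coker}(\nu-1)=0$. Thus the page is $(n-1)$-connected, and has the homotopy type of an $n$-complex. The binding is simply connected, and is therefore $(n-2)$-connected by duality.

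Durfee \cite{Du} and Kato \cite{Ka} proved that such an open book on $S^{2n+1}$, $n\geqslant3$, has a unimodular Seifert form, and is determined by that form up to orientation-preserving isomorphism. So the open books obtained from $f$ and $f'$ are isomorphic. The inserted balls are standard neighborhoods of points of the connected binding. By the disk theorem in the binding and the uniqueness of tubular neighborhoods, we may assume that the isomorphism matches them, with their parametrizations, according to the given bijection. Putting back the balls $\mathcal N$ yields $\varphi$.
\end{proof}

\section{Seifert Lattices}

A {\it Seifert lattice} is a free Abelian group $L$ of finite rank with a unimodular bilinear form $\langle\ ,\ \rangle$. We assume that the isometry $\Theta$ defined by $\langle\Theta a,b\rangle=\langle b,a\rangle$ has finite order. Sums of lattices are orthogonal on both sides.

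The sesquilinear extension of the form to $L\otimes\C$ can be diagonalized, with entries of modulus one. We call these entries the {\it phases} of $L$. Their squares are the eigenvalues of $\Theta$, and they classify $L\otimes\R$. Let $\sigma_l(L)$ be the sum of the $l$-th powers of the phases, and let $\sigma:=\sigma_1$. These real numbers are additive under sums and multiplicative under tensor products, and $|\sigma(L)|\leqslant\rank L$.

We write $L\approx L'$ if the phases agree and, for every prime $p$, the $\Z_p[\Theta]$-modules $L\otimes\Z_p$ and $L'\otimes\Z_p$ are isomorphic. This relation is compatible with sums and tensor products. We call $L$ {\it $N$-free} if $\Theta^N=1$ and every $L\otimes\Z_p$ is free over $\Z_p[\Theta]/(\Theta^N-1)$.

Let $S$ be weighted homogeneous, with positive weights, on $Y=\C^s$ or on $Y=\C^*\times\C^{s-1}$. Put $L(S):=H_s(Y,\{\re S>0\})$. A class is represented by a thimble, that is, a relative cycle whose boundary is dragged to infinity by the action of $\R_{>0}$. We pair two classes by intersecting the first thimble with the image of the second under the half-turn which multiplies $S$ by $e^{\pi i}$. For $s\geqslant3$, this is the linking form of the page in $S^{2s-1}$, respectively in $S^1\times\C^{s-1}$. We fix the sign in each dimension so that a sum of squares has the form $(1)$.

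If $g$ has an isolated critical point and is weighted homogeneous in new variables, then
\begin{equation}\label{ts}
L(S+g)\cong L(S)\otimes L(g).
\end{equation}
This is the theorem of Sakamoto \cite{Sa}, and its proof is not affected by a factor $\C^*$. Indeed, scaling the variables of $g$ shows that $\{\re(S+g)>0\}$ is homotopy equivalent to $\{\re S>0\}\cup\{\re g>0\}$. One then applies the K\"unneth formula to products of thimbles.

If $g$ has normalized weights $\omega_1,\dots,\omega_s$, its phases are the numbers $e^{\pi i(\alpha-s/2)}$, where the spectral numbers $\alpha$ are given by $\sum u^\alpha=\prod(u^{\omega_j}-u)/(1-u^{\omega_j})$; see \cite{St}, \cite{Ne}. In particular,
\begin{equation}\label{cot}
\sigma(L(g))=\prod_j\cot(\pi\omega_j/2).
\end{equation}

A {\it chain} is a polynomial $y_1^{a_1}y_2+\dots+y_{s-1}^{a_{s-1}}y_s+y_s^{a_s}$ with all $a_j\geqslant2$ and $a_s\geqslant3$. It has an isolated critical point. A Seifert lattice is {\it effective} if it is a non-empty sum of lattices $L(g)$, where each $g$ is a sum of chains in disjoint variables. By \eqref{ts}, a tensor product of effective lattices is effective.

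The next lemma says that any two ``positive'' differences of lattices become equal after multiplication by suitable effective lattices.

\begin{lem}\label{ratio}
Let $N\geqslant7$ be odd, and let $A,A',B,B'$ be $N$-free. Suppose that $\rank$ and $\sigma$ are both greater for $A$ than for $A'$, and both greater for $B$ than for $B'$. Then there are effective lattices $E$ and $H$, with $\Theta^N=1$, such that
$$(E\otimes A)\oplus(H\otimes B')\ \approx\ (E\otimes A')\oplus(H\otimes B).$$
\end{lem}

\begin{proof}
We use only sums of chains $g$ with an even number of variables and with weights in $\frac1N\Z$. For these, $\Theta^N=1$. Let $F=\Q(\cos(\pi/N))$. For a lattice with $\Theta^N=1$, put
$$[L]:=(\rank L,\sigma(L))\in\Q\times F.$$
The real places of $F$ are indexed by the $l$ prime to $2N$ with $0<l<N$, and the $l$-th place sends $\sigma$ to $\sigma_l$. Let $\mathcal Q$ be the set of quotients $[H]/[E]$ of effective lattices of the above kind. It is a multiplicative group which is closed under addition and contains $\Q_{>0}$. We claim that it contains every element whose two coordinates are positive real numbers.

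The element $[L(y_1^N+y_2^N)]=((N-1)^2,\cot^2(\pi/2N))$ generates the algebra $\Q\times F$. So $\mathcal Q$ contains all rational points of some open cone in $(\Q\times F)\otimes\R$. Being a group, it contains all rational points near $1$, and hence all totally positive elements.

Now fix a place $l\neq1$, and put $c_1=\lceil N/l\rceil<N/2$. As in \cite{O1}, the divisions $N=a_jc_j+c_{j+1}$, continued until the remainder is zero, produce a chain with weights $c_1/N>c_2/N>\cdots$. The number $\cot(\pi lc/2N)$ is negative for $c=c_1$ and positive for $0<c<c_1$. After adding $y^N$, if necessary, to make the number of variables even, we have a lattice with $\sigma_l<0$. By adding a suitable totally positive element to its class, we obtain an element of $\mathcal Q$ which is negative at $l$ and at no other place. Products of such elements give every sign pattern at the places $l\neq1$. This proves the claim.

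Thus we can choose $E$ and $H$ with $[E]([A]-[A'])=[H]([B]-[B'])$. Tensor both $E$ and $H$ with $L(y_1^p+y_2^p)$, for each prime $p\mid N$. The two lattices in the statement are now $N$-free of the same rank. So their local modules agree, and so do their $\sigma_l$ for even $l$. For $l$ prime to $2N$, their $\sigma_l$ agree by Galois conjugation. If $l$ is odd and divisible by a prime $p\mid N$, both $\sigma_l$ vanish, because $\sigma_l(L(y^p))=0$. The phases are $2N$-th roots of unity, and so they agree by Fourier inversion.
\end{proof}

Let $g^*:=y_1^3+\dots+y_6^3+y_7^7+y_8^{11}$.

\begin{lem}\label{isometry}
Suppose that $L\approx L'$, and that the order of $\Theta$ is prime to $3\cdot7\cdot11$. Then, for some $m\geqslant1$,
$$(L\otimes L(g^*))^{\oplus m}\cong(L'\otimes L(g^*))^{\oplus m}.$$
\end{lem}

\begin{proof}
Put $\Lambda=L\otimes L(g^*)$ and $\Lambda'=L'\otimes L(g^*)$. A power $\zeta$ of $\Theta$ satisfies the $77$-th cyclotomic polynomial. So $\theta=(1-\zeta)^{-1}$ lies in $\Z[\Theta]$. If $*$ denotes the adjoint, then $\theta+\theta^*=1$, and $\theta-\theta^*$ is a unit.

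Fix a prime $p$, and identify the modules $\Lambda\otimes\Z_p$ and $\Lambda'\otimes\Z_p$. Their endomorphism ring $\mathcal R$ has the involution $*$. The two forms are related by $\langle a,b\rangle'=\langle ua,b\rangle$, where $u=u^*$ is a unit of $\mathcal R$. Let $J$ be the radical of $\mathcal R$. The involution is non-trivial on the center of each simple factor of $\mathcal R/J$ that it preserves. Non-degenerate Hermitian forms over finite fields are classified by rank, and so $u\equiv a^*a$ modulo $J$ for some unit $a$. If $u=1+j$ with $j\in J^s$, then $u\equiv(1+\theta j)^*(1+\theta j)$ modulo $J^{2s}$. By iteration, $u=a^*a$ exactly. Hence $\Lambda$ and $\Lambda'$ are isometric over every $\Z_p$, as well as over $\R$.

The space $\Lambda\otimes\Q$ is a sum of Hermitian spaces $V_d$ over imaginary cyclotomic fields, one for each order $d$ of an eigenvalue. By the Hasse principle for Hermitian forms \cite{La}, we may identify $\Lambda'\otimes\Q$ with it. Then $\Lambda'=\gamma\Lambda$ for a finite adelic point $\gamma$ of $\prod U(V_d)$. The phases of the six cubes include all sixth roots of unity. So every $V_d$ is indefinite, and in particular has dimension at least two.

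Let $\mathcal K$ be the adelic stabilizer of $\Lambda$. The finite adelic points of the torus $\prod U(\det V_d)$, modulo its rational points and $\det\mathcal K$, form a finite group. Let $m$ be its order. Then $\gamma^{\oplus m}$ is the product of a rational isometry, an adelic point of $\prod SU(V_d^{\oplus m})$, and an element stabilizing $\Lambda^{\oplus m}$. By strong approximation \cite{PR}, the rational points of an indefinite special unitary group are dense in its finite adelic points. So the middle factor may be taken to be rational, which proves the lemma.
\end{proof}

\section{Blocks}

Put $b_1=85$, $b_0=19\cdot85$ and $N_j=235\,b_j$. Each $b_j$ and $N_j$ is congruent to $1$ modulo $6$, divisible by $17$, and prime to $7\cdot11\cdot13$. Also $13b_1<b_0$. We use five families $h_t(x,w)$ of plane curves, where $j=0,1$:
$$
\begin{array}{lll}
(\mathrm M)& h_t=w(w^{13}-\psi)^{17}(w^{13}+\psi), & \psi=x^{b_0}+tx^{13b_1};\\[2pt]
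(\mathrm B_j)& h_t=w^{17}+\psi, & \psi=tx^{N_j};\\[2pt]
(\mathrm S_j)& h_t=w(w^{234}-\psi^{18}), & \psi=x^{13b_j}+tx^{b_j}.
\end{array}
$$
Let $d\in\{17,235\}$ be the degree of $h_t$ in $w$.

For fixed $t$, a change of the coordinate $x$ turns $\psi$, if it is not zero, into a power of $x$. Then $h_t$ becomes a weighted homogeneous polynomial $h$ of some degree $N$, where $x$ has weight $q$ and $w$ has weight $N/d$. Let $m+1$ be the number of components of $V(h)$. The {\it block lattice} of $h_t$ is $L(S)$, for
$$S=h(x,w)+x\,k(z)\quad\text{on}\quad Y=\C^*\times\C^3 .$$
The following table names these lattices. Its last column counts the multiple components of $h$, all of which have multiplicity $17$.
$$
\begin{array}{llcccc|c}
 & & q & N & m & \text{lattice} & \text{multiple components}\\ \hline
(\mathrm M) & t=0 & 13 & N_0 & 2 & P_0 & 1\\
 & t\neq0 & 1 & N_1 & 26 & P_1 & 13\\
(\mathrm B_j) & t=0 & 1 & N_j & 0 & 0 & 1\\
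 & t\neq0 & 1 & N_j & 16 & Q_j & 0\\
(\mathrm S_j) & t=0 & 1 & N_j & 234 & U_j & 0\\
 & t\neq0 & 13 & N_j & 18 & R_j & 0
\end{array}
$$

A {\it block} is a pair $(h_t,g)$, where $h_t$ is one of these families and $g(y)$ is a sum of chains. Take a finite list of blocks, indexed by $i\in I$, in disjoint sets of variables $(x_i,w_i,z_i,y_i)$ and with separate parameters $t_i$. For $\mathbf t\in\D^I$, define
\begin{equation}\label{family}
f_{\mathbf t}=\sum_i\Big(h_{i,t_i}(x_i,w_i)+x_i\,k(z_i)+g_i(y_i)\Big)+\sum_v c_v\,v^e+\sum_i\sum_u c_{iu}\,x_i^4u^2 .
\end{equation}
Here $v$ runs through all of the $z$- and $y$-variables, and $u$ runs through all of the variables outside of block $i$. The integer $e\geqslant235$ is large, and the coefficients are generic. In $\rho$, we give the $x_i$ the exponent $2$, and all other variables the exponent $2e$.

\begin{prop}\label{add}
For each $\mathbf t\in\D^I$:

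\smallskip
\noindent a) the germ $\Sigma f_{\mathbf t}$ consists of the origin and one branch for each multiple component of each $h_{i,t_i}$; this branch is standard, of type $\omega^{17}+g_i+(\text{a sum of squares})$;

\smallskip
\noindent b) $L(f_{\mathbf t})\cong L_{\mathrm{out}}\oplus\bigoplus_i L_{i,t_i}\otimes L(g_i)$, where $L_{i,t_i}$ is the block lattice of $h_{i,t_i}$, and the form $L_{\mathrm{out}}$ is independent of $\mathbf t$.
\end{prop}

\begin{proof}
Let $f_*$ be obtained from \eqref{family} by replacing each $h_{i,t_i}$ with $w_i^{d_i}$. Let $\M(X)$ be the largest modulus of a monomial of $f_*$. Near the origin, put
$$\Omega_i:=\{\M<|x_i|^{20}\}.$$
Every monomial $x^aw^c$ of $h_t-w^d$ satisfies
\begin{equation}\label{deep}
c<d\quad\text{and}\quad a\geqslant100(1-c/d).
\end{equation}
The estimates in Steps 1--3 are uniform in $\mathbf t$.

\smallskip
{\it Step 1: outside of the $\Omega_i$.} No non-empty partial sum of the terms of $f_*$ has a singular zero in the torus. If the sum involves a generic coefficient, this follows from Sard's theorem. If it does not, its exponent vectors are linearly independent. Apply this to each orbit of the compact toric variety defined by the monomials of $f_*$. We obtain the usual inequality for a Newton non-degenerate function:
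$$|f_*|+\sum|X_j\,\partial f_*/\partial X_j|\geqslant\text{const}\cdot\M .$$
Outside of the $\Omega_i$, we have $\M>0$ for $X\neq\mathbf 0$, and the monomials in \eqref{deep} are $o(\M)$. So Lemma \ref{milnor} applies there. Thus, for small $r$, the restriction of $f_{\mathbf t}$ to $\Sp_r$ is fibered outside of the $\Omega_i$.

\smallskip
{\it Step 2: a normal form on $\Omega_i$.} We drop the index $i$, and write $u$ for the vector of variables outside of the block. On $\Omega$ we have $u=O(|x|^8)$, and $|z_1|^2,|z_2|^3<|x|^{19}$. In particular, the $\Omega_i$ are disjoint.

The terms of $f_{\mathbf t}$ which involve $u$ are $x^4\sum c_uu^2$ and terms of degree at least three in $u$. Their sum is $x^4\,u^{\mathsf T}(C+A)u$, where $C$ is constant, diagonal and invertible, and $A=O(|u|/|x|^4)=O(|x|^4)$ is holomorphic and symmetric. Taking a square root of this matrix, we obtain coordinates $\hat u=x^2(C^{1/2}+O(|x|^4))u$ in which the sum is $\sum\hat u^2$.

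The terms $c_vv^e$ in the variables $z$ are absorbed into $xk(z)$ by multiplying $z_1$ and $z_2$ by functions close to $1$. For large $e$, finite determinacy absorbs those in the variables $y$ into $g$, by a change of $y$ which is tangent to the identity to high order. Thus, on $\Omega$,
\begin{equation}\label{normal}
f_{\mathbf t}=h_t(x,w)+x\,k(\hat z)+g(\hat y)+\sum\hat u^2 ,
\end{equation}
in coordinates which depend smoothly on $\mathbf t$.

\smallskip
{\it Step 3: the tubes.} Choose a smooth weighted norm, depending only on the moduli of the variables, which has degree one for the weights of $w^d+k+g+\sum\hat u^2$. Let $\delta$ be its value at $(w,|x|^{1/2}\hat z_1,|x|^{1/3}\hat z_2,\hat y,\hat u)$. The set $\{\delta\leqslant|x|^{30}\}$ lies in $\Omega$. Let $\T$ be its intersection with $\Sp_r$.

Consider a point of $\Omega\cap\Sp_r$ at which $\delta\geqslant|x|^{30}$. Put $x=r\tau$, and rescale the other coordinates and the function so that $\delta$ becomes $1$ at this point. By \eqref{deep}, the rescaled function is $C^1$-close to $\tau k+w^d+g+\sum\hat u^2$. On $\Omega$, the function $\rho-|x|^2$ and its first derivatives in the coordinates $(\log x,w,\hat z,\hat y,\hat u)$ are $O(|x|^6)$. So $\Sp_r$ is $C^1$-close to $\{|\tau|=1\}$.

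The model function is fibered on the boundary of the model tube, and this is an open condition. Hence $\T\cong S^1\times B^{2n}$, and $f_{\mathbf t}$ is fibered both on $\partial\T$ and on $(\Omega\cap\Sp_r)-\T$. Moreover, its page in $\partial\T$ is a homology circle, by \eqref{circle}.

The Mayer--Vietoris sequence now splits the $n$-th homology of the page into a summand from each tube and a summand from the exterior of the tubes. An $n$-cycle in a tube bounds in that tube, and so these summands are orthogonal for the linking form. By Step 1 and Ehresmann's theorem, the exterior parts of the pages are isotopic for all small $r$ and all $\mathbf t$. This gives $L_{\mathrm{out}}$.

\smallskip
{\it Step 4: inside a tube.} Fix $\mathbf t$. Change the coordinate $x$ so that $h_t$ becomes $h$, and absorb the resulting unit into $\hat z$. Then \eqref{normal} is the weighted homogeneous function $S+g+\sum\hat u^2$. Its $\R_{>0}$-action preserves the argument. It carries $\T$ onto a region of $S^1\times\C^n$ which is, up to a small isotopy, $\{\delta\leqslant R\}$. Since $N/q>30$, we have $R\to\infty$ as $r\to0$. As in Step 3, the function is fibered on all large level sets of $\delta$. So the page in this region is a deformation retract of the page in $S^1\times\C^n$. Now b) follows from \eqref{ts}.

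By Step 1 and \eqref{normal}, the branches of $\Sigma f_{\mathbf t}$ are the multiple components of the $h$, in the planes $\hat z=\hat y=\hat u=0$. The change from $u$ to $\hat u$ contributes an even winding number to the Jacobian, and the other changes made so far contribute none. So the branch of a block $(\mathrm B_j)$ is standard, with $\tau=x$ and $\omega=w$.

For a branch of a block $(\mathrm M)$, let $b=N/235$. Write $x=\tau^q$ and $w=\tau^b(\zeta+\eta)$, where $\zeta$ is a $13$-th root of unity and $\eta=0$ on the branch. Then $h=\omega^{17}$, where $\omega$ is $\tau^{N/17}\eta$ times a unit in $\eta$. This change contributes the winding number $q-1+b-N/17$, which is even. If $q=13$, we also write $x\,k(\hat z)=\tau\,k(\tau^6\hat z_1,\tau^4\hat z_2)$, which contributes $-10$. This proves a).
\end{proof}

By Propositions \ref{classify} and \ref{add}, the block lattices are unimodular.

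\begin{lem}\label{blocks}
Each block lattice is $N$-free, of rank $2mN$. Moreover, $\sigma(Q_j)>10N_j$ and $\sigma(U_j)>100N_j$.
\end{lem}

\begin{proof}
Let $\mathcal L$ be the rank two local system on $\C^*$ formed by the Milnor lattices of the functions $xk(z)$. Its monodromy minus the identity is invertible, and so $H_*(\C^*;\mathcal L)=0$. Let $F_h=\{h=1,\ x\neq0\}$. The argument for \eqref{ts}, applied over each $x$, gives
$$H_s(Y,\{\re S>0\})\cong H_{s-2}(\C^*\times\C,F_h;\mathcal L)\cong H_{s-3}(F_h;\mathcal L).$$
Every component of the open curve $F_h$ contains a loop on which $x$ has winding number one. So these groups vanish unless $s=4$, and $L(S)$ is free of rank $-2\chi(F_h)$. The curve $F_h$ is an $N$-fold cover of $\C$ minus $m+1$ points. Thus the rank is $2mN$.

As $N\equiv q$ modulo $6$, the weights $(N-q)/2$ and $(N-q)/3$ of $z_1$ and $z_2$ are integers. As $q$ is prime to $N$, the monodromy generates a free action of $\Z/N$ on the pair $(Y,S^{-1}(1))$. So $L(S)$ is the only homology group of a finite complex of free $\Z[\Z/N]$-modules, and therefore has finite projective dimension. Being $\Z$-free, it is projective by Rim's theorem \cite[Ch.~VI]{Br}. The ring $\Z[\Z/N]$ has connected spectrum, and its $p$-adic completions are semilocal. So $L(S)$ is $N$-free.

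For the inequalities, let $S_0=xk(z)+x^N$ on $\C^*\times\C^2$. On the six-fold cover $x=\xi^6$, with $z_1'=\xi^3z_1$ and $z_2'=\xi^2z_2$, this function becomes $\xi^{6N}+k(z')$. So $L(S_0)\otimes\R$ is the part of the lattice of the cover which is invariant under deck transformations, with its form scaled by a positive number. Only non-trivial characters of the $\xi$-factor contribute, and so it does not matter that $\xi=0$ has been removed.

The invariant eigenlines have the phases $\exp\pi i\big(\frac a{6N}+\frac c3-1\big)$, where $c\in\{1,2\}$, $0<a<6N$, and $a+3+2c\equiv0$ modulo $6$. Summing two geometric series, we find, for $N=N_j$,
$$\sigma(L(S_0))=\frac{2\cos(\pi/6+\pi/3N)}{\sin(\pi/2N)}>N.$$
Now $Q_j=L(w^{17})\otimes L(S_0)$. The polynomial $w(w^{234}-x^{234b_j})$ is joined to $w^{235}+x^{N_j}$ through reduced polynomials, monic in $w$, with the same weights. So $U_j\cong L(w^{235})\otimes L(S_0)$. Finally, apply \eqref{cot}, with $\cot(\pi/34)>10$ and $\cot(\pi/470)>100$.
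\end{proof}

\section{The Main Theorem}

A block $(\mathrm M)$ gains twelve branches when it is deformed, and each block $(\mathrm B_j)$ loses one. So we use them in {\it packets}: one block $(\mathrm M)$, six blocks $(\mathrm B_0)$ and six blocks $(\mathrm B_1)$, all with copies of the same $g$. The blocks $(\mathrm S_j)$ have no branches, and serve to cancel the change in the Seifert form.

\begin{thm}\label{main}
There is a list of blocks for which the family \eqref{family}, with all $t_i$ equal to $t$, has properties a), b) and c) of the Main Theorem. This family is not equisingular at the critical set, and is not topologically trivial as a family of functions or of embedded hypersurfaces.
\end{thm}

\begin{proof}
We write tensor products as products, and $6Q$ for $Q^{\oplus6}$. By Lemma \ref{blocks} and the bound $|\sigma|\leqslant\rank$, we have
$$
\begin{array}{c|cc}
\text{difference} & \rank & \sigma\\ \hline
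6Q_0-P_0 & 188N_0 & >(60-4)N_0\\
(6Q_1\oplus P_1)-0 & 244N_1 & >(60-52)N_1\\
U_j-R_j & 432N_j & >(100-36)N_j .
\end{array}
$$
So Lemma \ref{ratio}, applied with $N_0$ and with $N_1$, gives effective lattices $E_j$ and $H_j$ such that
$$E_0(6Q_0)\oplus H_0R_0\approx E_0P_0\oplus H_0U_0,\qquad E_1(6Q_1\oplus P_1)\oplus H_1R_1\approx H_1U_1 .$$
Multiply the first relation by $E_1$ and the second by $E_0$, and add them. All of the operators $\Theta$ here have order dividing $N_0=19N_1$, and so Lemma \ref{isometry} applies. We absorb $L(g^*)^{\oplus m}$ into the effective factors. This yields effective lattices $E$, $H_0'$ and $H_1'$, and an isometry
\begin{equation}\label{balance}
E\,(P_1\oplus6Q_0\oplus6Q_1)\oplus H_0'R_0\oplus H_1'R_1\ \cong\ E\,P_0\oplus H_0'U_0\oplus H_1'U_1 .
\end{equation}

For each summand $L(g)$ of $E$, take a packet with that $g$. For each summand $L(g)$ of $H_j'$, take a block $(\mathrm S_j)$ with that $g$. Let $f_t$ be the resulting family.

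By Proposition \ref{add}, a packet contributes $1+12$ branches to $\Sigma f_0$, and $13$ branches to $\Sigma f_t$ for $t\neq0$. All of these are standard, of the same type. In particular, a) holds. By the same proposition, $L(f_0)$ is the sum of $L_{\mathrm{out}}$ and the right side of \eqref{balance}, while $L(f_t)$, for $t\neq0$, is the sum of $L_{\mathrm{out}}$ and the left side. So Proposition \ref{classify} gives b).

Let $p\neq\mathbf 0$ be a point near the origin on the $x$-axis of a block $(\mathrm B_j)$. It lies in $\Sigma f_0$. On a neighborhood of $p$ which does not depend on $t$, formula \eqref{normal} reads
$$f_t=w^{17}+tx^{N_j}+x\,k(\hat z)+g(\hat y)+\sum\hat u^2 .$$
For $t\neq0$, this function has no critical point with $x\neq0$. This proves c).

Any of the three trivializations in the statement may be normalized to be the identity at $t=0$, and would carry $\Sigma f_0$ into $\Sigma f_t$. For embedded hypersurfaces, this uses the theorem of A'Campo and L\^e that smoothness is an embedded topological invariant \cite{AC}, \cite{Le}; our germs are reduced, since their critical loci are curves. Then $p$ would be a limit of critical points of the $f_t$ with $t\neq0$, contrary to c).
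\end{proof}

Say that a topological type $\mathcal A$ {\it deforms to} a type $\mathcal B$ if some holomorphic family of germs has type $\mathcal A$ at $t=0$ and type $\mathcal B$ for all small $t\neq0$.

\begin{cor}
There are two distinct topological types of germs with one-dimensional critical loci, each of which deforms to the other.
\end{cor}

\begin{proof}
Give the blocks $(\mathrm M)$ the parameter $s$, and all other blocks the parameter $t$. By Propositions \ref{classify} and \ref{add}, the type of $f_{s,t}$ depends only on which parameters vanish. The germs $f_{0,0}$ and $f_{s,t}$, with $st\neq0$, have the same type $\mathcal A$. For $s\neq0$, the germ $f_{s,0}$ has $25$ branches in each packet instead of $13$, and so has a different type $\mathcal B$. The required families are $s\mapsto f_{s,0}$ and $t\mapsto f_{1,t}$.
\end{proof}

\section{Comments and Questions}

The number of variables in our family is enormous, and we have not estimated it. It depends on the lattices given by Lemma \ref{ratio} and on the class number in Lemma \ref{isometry}. Moreover, Proposition \ref{classify} is a high-dimensional statement.

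\begin{ques}
Does Conjecture \ref{conj} hold for surfaces in $\C^3$?
\end{ques}

Fern\'andez de Bobadilla and Pe\l ka proved in \cite{BP} that a family of isolated singularities with constant topological type is equimultiple, and they note that the non-isolated case is open. Our family does not decide that case: every $f_t$ has multiplicity three, although the multiplicity of the curve $\Sigma f_t$ jumps. The Main Theorem does show that the question for families of constant type cannot be answered by first proving that they are topologically trivial.

\begin{ques}
Is there a family of reduced germs with constant topological type and non-constant multiplicity?
\end{ques}

\end{document}
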